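\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Moment sums and Dixmier traces for self-similar measures with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In any non-degenerate analytic family of self-similar measures on the line, with arbitrary overlaps, we find the exact asymptotic form of the multifractal moment sums for all parameters outside a set of Hausdorff dimension zero. One exceptional set serves for all weights and all subcritical $q\geq 0$. This removes the subexponential error from the dimension theorems of Hochman, Shmerkin, and Barral and Feng, and shows that Dixmier traces recover the auxiliary multifractal measures in the presence of overlaps. Exponential separation alone does not imply these conclusions.
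\end{abstract}

\section{Introduction}

The purpose of this paper is to carry the noncommutative integration of multifractal measures over to measures with overlaps. This requires estimates for moment sums that are correct up to a constant factor, and these estimates are our main result.

Connes \cite{C} built a spectral triple from the gaps of a Cantor set $F$. When $F$ is self-similar with disjoint pieces, the Dixmier trace gives integration against Hausdorff measure, see Guido and Isola \cite{GI}. Falconer and Samuel \cite{FS} found a multifractal version. For a self-similar measure $\mu$ on such a set, with ratios $r_i$ and weights $p_i$, let $\beta(q)$ solve $\sum_i p_i^q|r_i|^{\beta}=1$. They obtained from a Dixmier trace the self-similar measure $\nu_q$ with weights $p_i^q|r_i|^{\beta(q)}$. Related results for Gibbs measures are in \cite{KS,Sha}. The geometric input that makes the trace in \cite{FS} positive and finite is the moment condition
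\be
\sum_B\mu(B)^q\asymp r^{-\beta(q)},\label{moment}
\ee
where $B$ runs over the grid intervals of length $r$. Under the open set condition such estimates come from renewal theory \cite{La,LW,Ol}.

With overlaps it is already hard to find the exponent in (\ref{moment}). Assuming exponential separation, this was done by Hochman \cite{H} for $q=0$, by Shmerkin \cite{Shm} for $q>1$, and by Barral and Feng \cite{BF} for $0<q<1$. The recent proofs of the exact overlaps conjecture \cite{KK,OAI} give the dimensions of self-similar sets and measures without that assumption. All these results leave a factor $r^{o(1)}$, which is enough to make a Dixmier trace zero or infinite. The closest earlier result at the level of constants is that of Peres, Simon and Solomyak \cite{PSS}, who showed that in certain transversal families almost every attractor has positive packing measure.

We prove (\ref{moment}) in every non-degenerate analytic family, outside a set of parameters of Hausdorff dimension zero. It holds simultaneously for all weights and, apart from the critical cases, for all $q\geq0$ at which $\beta(q)$ can be the right exponent. Moreover, the normalised moments converge or are asymptotically periodic, and they are distributed according to $\nu_q$ (Theorem \ref{main}). For example, the Bernoulli convolution with ratio $\lambda$ and bias $p$ satisfies (\ref{moment}) whenever $q>1$ and $p^q+(1-p)^q>\lambda^{q-1}$, provided $\lambda$ avoids one set of dimension zero. An exceptional set is unavoidable, even among exponentially separated systems (Proposition \ref{example}).

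The main step is to show that the first level pieces of $\nu_q$ are mutually singular at a power rate (Proposition \ref{key}). A cylinder may be overlapped by exponentially many different cylinders as the parameter varies. We use entropy growth under convolution to show that nearly all the overlap comes from a short list of them, which is fixed as the parameter ranges over a comparatively long interval. Few parameters can realise an overlap from a short list.

Section 2 recalls the operator theory and Section 3 states the main theorem. Sections 4 and 5 contain its proof, and Section 6 evaluates the Dixmier traces.

\section{Spectral triples and singular traces}

We write $a\lesssim b$ for $a=O(b)$, $a\asymp b$ when $a\lesssim b\lesssim a$, and $a\sim b$ when $a/b\to1$.

Let $I_n$ be a bounded sequence of intervals with endpoints $b_n^-<b_n^+$ and lengths $|I_n|\to0$, and let $S$ be the closure of the set of endpoints. On $\bigoplus_n\mathbb C^2$ put
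\be
\xi(f)=\bigoplus_n\begin{pmatrix}f(b_n^-)&0\\0&f(b_n^+)\end{pmatrix}\quad(f\in C(S)),\qquad
D=\bigoplus_n\frac1{|I_n|}\begin{pmatrix}0&1\\1&0\end{pmatrix}.\label{triple}
\ee
Then $D^{-1}$ is compact and $[D,\xi(f)]$ is bounded for Lipschitz $f$, so we have a spectral triple. Taking the $I_n$ to be the gaps of a Cantor set gives the triple of Connes.

A compact operator $T$ with singular values $\sigma_1\geq\sigma_2\geq\cdots$ lies in $\cL^{1,\infty}$ if the sequence $(\log n)^{-1}\sum_{k\leq n}\sigma_k$ is bounded. A {\it Dixmier trace} $\tau_\omega$ is a positive trace on this ideal, given on positive operators by a suitable generalised limit of that sequence, see \cite{C}. An operator is {\it measurable} if all Dixmier traces agree on it.

\begin{lem}\label{trace}
Let $T$ act on the $n$th summand as the scalar $a_n\geq0$, where $a_n\to0$. Let $\nu$ be a probability measure on $S$ and let $c>0$. Suppose that
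$$\sum_{a_n>t}\big(f(b_n^-)+f(b_n^+)\big)a_n\sim c\log(1/t)\int f\,d\nu\qquad(t\to0)$$
for a dense set of strictly positive $f\in C(S)$. Then $T\in\cL^{1,\infty}$, and $\tau_\omega(\xi(f)T)=c\int f\,d\nu$ for all $f\in C(S)$ and all Dixmier traces.
\end{lem}

\begin{proof}
Take $f$ in the dense set and let $\sigma_k$ be the singular values of $\xi(f)T$. Since $f\asymp1$, the function $\Sigma(t)=\sum_{\sigma_k>t}\sigma_k$ has the same asymptotics as the given sum. For $0<\epsilon<1$ and large $n$, at most $n^{1-\epsilon}\Sigma(n^{\epsilon-1})\leq n$ of the $\sigma_k$ exceed $n^{\epsilon-1}$. Hence
$$\Sigma(n^{\epsilon-1})\leq\sum_{k\leq n}\sigma_k\leq\Sigma(1/n)+1.$$
This gives the result for such $f$, and the rest follows by linearity and continuity.
\end{proof}

\section{Self-similar measures with overlaps}

Let $\psi_i(x)=r_ix+t_i$ for $1\leq i\leq m$, where $m\geq2$ and $0<|r_i|<1$, and let $F$ be the attractor. The system is {\it lattice} if the $\log|r_i|$ generate a discrete subgroup of $\R$. All probability vectors are taken to have positive entries. Given such a vector $p$, let $\mu=\sum_ip_i\psi_i\mu$ be the corresponding self-similar measure.

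For a word $w$, the symbols $\psi_w$, $r_w$, $p_w$ denote the usual compositions and products, and $p(\mathcal W)=\sum_{w\in\mathcal W}p_w$ for a set of words $\mathcal W$. We write $X(\bi)\in F$ for the point coded by an infinite sequence $\bi$, and put $x_w=X(w111\ldots)$. Let $\cU_k$ be the set of words with $|r_w|\leq2^{-k}$ that have no proper prefix with this property.

For a probability vector $\pi$ put
$$d(\pi)=\frac{\sum_i\pi_i\log\pi_i}{\sum_i\pi_i\log|r_i|}.$$
The function $\beta(q)$ defined by $\sum_ip_i^q|r_i|^{\beta(q)}=1$ is analytic and convex, with $\beta(1)=0$. The {\it auxiliary measure} $\nu_q$ is the self-similar measure with weights $\pi_i=p_i^q|r_i|^{\beta(q)}$. For these weights $d(\pi)$ equals $d_q:=\beta(q)-q\beta'(q)$. We call $q$ {\it subcritical} if
$$0\leq q\leq1\ \text{ and }\ d_q<1,\qquad\text{or}\qquad q>1\ \text{ and }\ \beta(q)>1-q.$$
In the second case convexity gives $d_q\leq-\beta(q)/(q-1)$, so again $d_q<1$. The subcritical $q$ form an open subset of $[0,\infty)$. If the similarity dimension $s=\beta(0)$ is less than $1$, every $q\geq0$ is subcritical.

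With $B(x,r)=[x-r,x+r]$ and the convention $0^0=0$, define the {\it normalised moments}
$$M_q(f,r)=r^{\beta(q)-1}\int_\R f(x)\,\mu(B(x,r))^q\,dx,\qquad M_q(r)=M_q(1,r).$$
For $q\geq0$ we have $M_q(r)\asymp r^{\beta(q)}\sum_B\mu(B)^q$, so (\ref{moment}) says that $M_q(r)\asymp1$. Beyond the critical cases this fails by a power of $r$. That follows from H\"older's inequality if $q>1$ and $\beta(q)<1-q$; for $q<1$ and $d_q>1$ see \cite{BF}.

Now let $r_i$ and $t_i$ be real analytic functions of a parameter $\theta$ in a compact interval $\Theta$. Following \cite{H}, we call the family {\it non-degenerate} if $\theta\mapsto X_\theta(\bi)-X_\theta(\bj)$ is not identically zero whenever $\bi$ and $\bj$ have different first letters. For instance, every system with distinct $t_i$ belongs to the non-degenerate family $x\mapsto\theta r_ix+t_i$, because the differences are then power series in $\theta$ with non-zero constant term.

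\begin{theo}\label{main}
For each non-degenerate family there is a set $E\subset\Theta$ of Hausdorff dimension zero such that the following hold for all $\theta\notin E$, all probability vectors $p$ and all subcritical $q$.

$(a)$ $M_q(r)\asymp1$ for $0<r\leq1$. Thus the moment condition $(\ref{moment})$ is satisfied.

$(b)$ As $r\to0$, $M_q(r)$ converges to a number $c_q\in(0,\infty)$ if the system is not lattice. In the lattice case it is asymptotic to a periodic function of $\log r$, with mean $c_q\in(0,\infty)$.

$(c)$ $M_q(f,r)/M_q(r)\to\int f\,d\nu_q$ as $r\to0$, for every $f\in C(\R)$.
\end{theo}

Non-degeneracy is used only through the next lemma, a version of the transversality estimate in \cite{H}.

\begin{lem}\label{sublevel}
There is an integer $N$ such that, uniformly over $\bi,\bj$ with different first letters and over $\rho>0$, the set $\{\theta\in\Theta:|X_\theta(\bi)-X_\theta(\bj)|\leq\rho\}$ is covered by $N$ intervals of length $O(\rho^{1/N})$.
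\end{lem}

\begin{proof}
The differences extend holomorphically to a fixed complex neighbourhood of $\Theta$, where they form a compact family not containing $0$. Given one of them, choose a rectangle around $\Theta$ with no zero on its boundary. All nearby members $\Delta$ of the family have the same number of zeros $z_1,\dots,z_n$ in the rectangle. The minimum principle for $\Delta(z)/\prod_l(z-z_l)$ then gives $|\Delta(\theta)|\gtrsim\prod_l|\theta-z_l|$ on $\Theta$. Compactness completes the proof.
\end{proof}

Say that a system is {\it exponentially separated} if there is $c>0$ such that, for all large $n$, distinct words $u,v$ of length $n$ satisfy $|x_u-x_v|\geq c^n$. This implies the separation hypotheses of \cite{H,Shm}. By Lemma \ref{sublevel}, applied after removing a common prefix, the parameters at which the inequality fails for given $c$ and $n$ lie in $Nm^{2n}$ intervals of length $O((c/r_{\min})^{n/N})$, where $r_{\min}=\min_{i,\theta}|r_i(\theta)|$. Hence the set $E_0$ of parameters without exponential separation has dimension zero.

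A {\it $k$-cell} is an interval $[a2^{-k},(a+1)2^{-k})$ with $a\in\mathbb Z$. Entropy is measured in bits, and $H_k(\lambda)$ is the entropy of a measure $\lambda$ on the partition into $k$-cells. We use two known theorems.

\begin{theo}[{Hochman \cite[Theorems 1.1 and 2.8, Proposition 5.2]{H}}]\label{hochman}
Let $\nu$ be the self-similar measure of an exponentially separated system with weights $\pi$, and suppose $d=d(\pi)<1$. Then $H_L(\nu)/L\to d$. Given $\delta,C>0$ there is $c>0$ such that, for all large $L$ and all probability measures $\lambda$ on an interval of length $C$,
$$H_L(\lambda)\geq\delta L\quad\Longrightarrow\quad H_L(\lambda*\nu)\geq(d+c)L.$$
\end{theo}

\begin{theo}[{Shmerkin \cite[Theorem 6.6]{Shm}}]\label{shmerkin}
For an exponentially separated system, any weights $p$ and any subcritical $q>1$, we have $M_q(r)\leq r^{-o(1)}$ as $r\to0$.
\end{theo}

\section{Separating the pieces of a measure}

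In the next two lemmas the system is exponentially separated, $\nu$ is its self-similar measure with weights $\pi$, and $d=d(\pi)<1$. The first says that all but exponentially few cylinders are uncrowded. Shmerkin's theorem is put to a similar use in \cite{JR}.

\begin{lem}\label{good}
Given $\epsilon>0$ there is $\kappa>0$ such that, for all large $k$, there is a set $\cG\subset\cU_k$ with these properties:
\begin{itemize}
\item[(i)] $\pi(\cU_k\setminus\cG)\leq2^{-\kappa k}$ and $\#\cG\leq2^{(d+\epsilon)k}$;
\item[(ii)] each $k$-cell contains $x_w$ for at most $2^{\epsilon k}$ words $w\in\cG$.
\end{itemize}
\end{lem}

\begin{proof}
Let $b$ be the function $\beta$ for the weights $\pi$, so that $b(1\pm\eta)=\mp d\eta+O(\eta^2)$. First discard the words with $\pi_w<2^{-(d+\epsilon/2)k}$. Their total weight is at most
$$2^{-\eta(d+\epsilon/2)k}\sum_{w\in\cU_k}\pi_w^{1-\eta}\lesssim2^{(b(1-\eta)-\eta(d+\epsilon/2))k}.$$
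For a $k$-cell $I$ let $a(I)=\pi\{w\in\cU_k:x_w\in I\}$. This is at most the $\nu$-measure of a fixed enlargement of $I$. Now discard the words whose cell has $a(I)>2^{-(d-\epsilon/2)k}$. For small $\eta>0$, Theorem \ref{shmerkin} bounds their total weight by
$$2^{\eta(d-\epsilon/2)k}\sum_Ia(I)^{1+\eta}\leq2^{(\eta(d-\epsilon/2)+b(1+\eta)+o(1))k}.$$
Both bounds decay exponentially if $\eta$ is small enough. The remaining words satisfy (i) and (ii).
\end{proof}

The second lemma says that few translates of a set of size about $2^{dk}$ can capture a significant part of $\nu$. Its proof is a multiscale entropy argument of the kind introduced in \cite{H}.

\begin{lem}\label{few}
Given $\delta>0$, the following holds for all sufficiently small $\epsilon>0$ and all large $k$. If a Borel set $A$ meets at most $2^{(d+\epsilon)k}$ $k$-cells, then in each unit interval the set
$$\{y:\nu(A+y)\geq2^{-\epsilon k}\}$$
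meets at most $2^{\delta k}$ $k$-cells.
\end{lem}

\begin{proof}
Suppose there are more than $2^{\delta k}$ such points in a unit interval, lying in distinct $k$-cells, and let $y$ be uniformly distributed among them. Given $y$, choose $\bi$ according to $\pi^{\mathbb N}$ conditioned on $X(\bi)\in A+y$. This conditional law has relative entropy at most $\epsilon k$ with respect to $\pi^{\mathbb N}$. In particular, the mutual information of $y$ and $\bi$ is at most $\epsilon k$.

Write $z^j$ for the $j$-cell containing a number $z$, and $\bi|j$ for the prefix of $\bi$ in $\cU_j$. The variable $Z=X(\bi)-y$ takes values in $A$, so
\be
H(Z^k)\leq(d+\epsilon)k.\label{upper}
\ee
Fix a large $L$ and let $j$ run over $0,L,\dots,(\lfloor k/L\rfloor-1)L$. The pair $V_j=(\bi|j,y^j)$ determines $Z^j$ up to $O(1)$ choices, whence
\be
H(Z^k)\geq\sum_jH(Z^{j+L}\mid Z^j)\geq\sum_j\big(H(Z^{j+L}\mid V_j)-O(1)\big).\label{chain}
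\ee

We compare two laws for $(y,\bi|(j+L))$ given $V_j$. One is the true conditional law. In the other, $y$ has its true conditional law and $\bi|j$ is continued independently with weights $\pi$. Let $e_j$ be the expected relative entropy of the first with respect to the second. The chain rule gives $\sum_je_j\leq\epsilon k$. By Pinsker's inequality, the total variation distance between the two laws is $O(\sqrt{\epsilon L})$ on average over $j$ and $V_j$.

Up to an error $O(2^{-j-L})$, the variable $Z$ is a function of $(y,\bi|(j+L))$, and given $V_j$ it ranges over $O(2^L)$ cells of level $j+L$. So passing from one law to the other changes the average entropy of $Z^{j+L}$ by $O(1)+O(L\sqrt{\epsilon L})$. Under the second law this entropy is $H_L(\lambda*\nu)+O(1)$, where $\lambda$ is the conditional law of $-y/r_{\bi|j}$ given $V_j$. Note that $\lambda$ lives on an interval of bounded length.

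Next we show that $\lambda$ often has large entropy. If $\epsilon\leq\delta/8$ and $k$ is large,
$$\sum_jH(y^{j+L}\mid V_j)\geq\sum_jH(y^{j+L}\mid y^j,\bi)\geq H(y^k\mid\bi)-O(L)\geq\tfrac34\delta k.$$
The entropy of $y^{j+L}$ given any value of $V_j$ is at most $L$. It is therefore at least $\delta L/4$ with probability at least $\delta/2$, on average over $j$. In that event $H_L(\lambda)\geq\delta L/5$, and Theorem \ref{hochman} gives $H_L(\lambda*\nu)\geq(d+c)L$ with $c>0$ independent of $L$. In all cases $H_L(\lambda*\nu)\geq H_L(\nu)-O(1)$. Thus (\ref{chain}) yields
$$\frac{H(Z^k)}k\geq d+\frac{c\delta}2-o_{L\to\infty}(1)-O(\sqrt{\epsilon L})-O(L/k).$$
Choosing $L$ large, then $\epsilon$ small, then $k$ large contradicts (\ref{upper}).
\end{proof}

We now let the parameter vary.

\begin{prop}\label{key}
For each non-degenerate family there is a set $E\supset E_0$ of Hausdorff dimension zero with the following property. If $\theta\notin E$ and $\nu$ is a self-similar measure for this parameter whose weights satisfy $d(\pi)<1$, then there is $c>0$ such that, for $i\neq j$,
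\be
\frac1r\int\min\big\{\psi_i\nu(B(x,r)),\,\psi_j\nu(B(x,r))\big\}\,dx=O(r^c)\qquad(r\to0).\label{overlap}
\ee
\end{prop}

\begin{proof}
Fix $\delta>0$ and an integer $K\geq2/\delta$. For rational $\epsilon\in(0,\delta)$ and $\kappa>0$ and an integer $k_0$, let $\cC$ be the class of pairs $(\theta,\pi)$ such that:
\begin{itemize}
\item $\theta\notin E_0$, $d(\pi)<1$ and $\min_i\pi_i\geq\kappa$;
\item for all $k\geq k_0$, Lemma \ref{good} holds with $\epsilon$ and $\kappa$, and Lemma \ref{few} holds with $\delta$ and with $(K+1)\epsilon$ in place of $\epsilon$.
\end{itemize}
These countably many classes cover all pairs with $\theta\notin E_0$ and $d(\pi)<1$. We show that (\ref{overlap}) holds for the pairs in a given class $\cC$ provided $\theta$ avoids a set of dimension at most $4N\delta$. Taking the union of these sets over the classes, intersecting over $\delta=1,\frac12,\frac13,\dots$, and adding $E_0$ then gives $E$. Implied constants below depend only on the family, $K$ and $\cC$.

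\smallskip
{\it Step 1: reference systems.} Let $k$ be large. Divide the set of pairs $(\theta,\pi)$ with $\min_i\pi_i\geq\kappa$ into $O(k^m2^{2k})$ boxes, in each of which $\theta$ varies by at most $2^{-2k}$ and each $\pi_i$ varies by a factor of at most $1+1/k$. In every box that meets $\cC$ choose a reference pair $(\theta^0,\pi^0)\in\cC$. We work in one box and mark quantities belonging to its reference pair with a superscript $0$. Let $\cG\subset\cU=\cU_k$ be given by Lemma \ref{good} for the reference pair. For any $(\theta,\pi)$ in the box and any concatenation $w$ of at most $K$ words of $\cU$,
\be
r_w/r_w^0=1+O(k2^{-2k}),\qquad x_w-x_w^0=O(2^{-2k}),\qquad\pi_w\asymp\pi_w^0.\label{compare}
\ee

Write $u\in\cG^K$ as a concatenation of blocks $u_1\cdots u_K$, and put $u^{(l)}=u_1\cdots u_l$. Call $u,v\in\cG^K$ {\it partners at $\theta$} if their first letters differ and $|x_u-x_v|\leq C_12^{-Kk}$, where $C_1=2+4\sup_\theta\operatorname{diam}F_\theta$. Let $\cO$ be the set of $u$ that have a partner at $\theta$, and choose a partner $v(u)$ for each $u\in\cO$.

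Delete from the sum $\nu=\sum_{u\in\cU^K}\pi_u\psi_u\nu$ the words in $\cO$ and those outside $\cG^K$. What remains of $\pi_i\psi_i\nu$ and of $\pi_j\psi_j\nu$ cannot both charge an interval $B(x,r)$ with $r\leq2^{-Kk}$. For such $r$, the left side of (\ref{overlap}) is therefore
\be
\lesssim\pi^0(\cO)+2^{-\kappa k}.\label{reduce}
\ee

\smallskip
{\it Step 2: discarding thin pairs of prefixes.} Let $l\leq K$ and $x\in\R$. There are $O(2^{l\epsilon k})$ words $b\in\cG^l$ with $x_b-x=O(2^{-lk})$. Indeed, once the earlier blocks of $b$ are known, the next block $w$ has $x_w^0$ in a known interval of length $O(2^{-k})$, and Lemma \ref{good}(ii) applies.

For $0\leq l<K$ and $a,b\in\cG^l$ let
$$\cO(a,b)=\{u\in\cO:u^{(l)}=a,\ v(u)^{(l)}=b\}.$$
Call this set {\it thin} if $\pi^0(\cO(a,b))<2^{-(K+1)\epsilon k}\pi_a^0$. For each $a$ it is non-empty for only $O(2^{K\epsilon k})$ words $b$. So the thin sets have total $\pi^0$-weight $O(2^{-\epsilon k})$. Let $\cO'$ consist of the words of $\cO$ that lie in no thin set.

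\smallskip
{\it Step 3: a short list of partners.} Suppose $\cO(a,b)$ is not thin. At the parameter $\theta$ write $\psi_a^{-1}\psi_b(x)=\rho x+y$. Then $|\rho|\asymp1$ and $y=O(1)$. Put $\rho^0=r_b^0/r_a^0$. For $u\in\cO(a,b)$ and $v=v(u)$, the points $\psi_a(x_{u_{l+1}})$ and $\psi_b(x_{v_{l+1}})$ are within $O(2^{-(l+1)k})$ of each other. By (\ref{compare}) there is a constant $C_2$ with
\be
|y|\leq C_2,\qquad|x^0_{u_{l+1}}-\rho^0x^0_{v_{l+1}}-y|\leq C_22^{-k}.\label{next}
\ee
The blocks $u_{l+1}$ that occur in $\cO(a,b)$ have total $\pi^0$-weight at least $2^{-(K+1)\epsilon k}$. Let $A(a,b)$ be the closed $(C_1+C_2)2^{-k}$-neighbourhood of $\{\rho^0x_w^0:w\in\cG\}$. By (\ref{next}), the reference cylinders of all these blocks lie in $A(a,b)+y$. Hence $y$ belongs to
$$Y(a,b)=\big\{y\in[-C_2,C_2]:\nu^0(A(a,b)+y)\geq2^{-(K+1)\epsilon k}\big\}.$$
This set is defined for all $a,b\in\cG^l$ in terms of the reference pair alone. Since $A(a,b)$ meets $O(2^{(d^0+\epsilon)k})$ $k$-cells, Lemma \ref{few} shows that $Y(a,b)$ meets $O(2^{\delta k})$ $k$-cells.

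For $u\in\cG^K$ let $\cL(u)$ be the set of $v\in\cG^K$ such that, for each $l<K$, (\ref{next}) holds with $a=u^{(l)}$, $b=v^{(l)}$ and some $y\in Y(a,b)$. We have shown that $v(u)\in\cL(u)$ for $u\in\cO'$. Given $u$, $v^{(l)}$ and the $k$-cell of $y$, Lemma \ref{good}(ii) leaves $O(2^{\epsilon k})$ choices for $v_{l+1}$. Therefore
$$\#\cL(u)\lesssim2^{(\delta+\epsilon)Kk}.$$
The list $\cL(u)$ is the same for every $(\theta,\pi)$ in the box.

\smallskip
{\it Step 4: counting parameters.} Call $\theta$ {\it $k$-exceptional} for the box if
$$\pi^0\{u\in\cG^K:\text{some }v\in\cL(u)\text{ is a partner of }u\text{ at }\theta\}\geq2^{-\epsilon k}.$$
Cover $\Theta$ by a grid of intervals of length $2^{-Kk/N}$. By Lemma \ref{sublevel}, two given words are partners only for parameters in $O(1)$ grid intervals. Sum over $v\in\cL(u)$ and then over $u$ with the weights $\pi_u^0$. It follows that $O(2^{\epsilon k}2^{(\delta+\epsilon)Kk})$ grid intervals contain a $k$-exceptional parameter. Over all boxes the number is $O(k^m2^{4\delta Kk})$. So the set of $\theta$ that are $k$-exceptional for some box for infinitely many $k$ has Hausdorff dimension at most $4N\delta$.

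If $(\theta,\pi)\in\cC$ and $\theta$ is outside this set, then $\pi^0(\cO')<2^{-\epsilon k}$ for all large $k$, and so $\pi^0(\cO)\lesssim2^{-\epsilon k}$. Applying (\ref{reduce}) with $2^{-K(k+1)}<r\leq2^{-Kk}$ gives (\ref{overlap}).
\end{proof}

\section{Asymptotics of the moments}

Fix $\theta\notin E$, weights $p$ and a subcritical $q$. Write $\beta=\beta(q)$, $\pi_i=p_i^q|r_i|^\beta$ and $\nu=\nu_q$. The functions $g_i(x)=p_i\,\psi_i\mu(B(x,r))$ sum to $\mu(B(x,r))$. Put
$$e(r)=r^{\beta-1}\int\Big|\Big(\sum_ig_i\Big)^q-\sum_ig_i^q\Big|\,dx.$$
For bounded continuous $f$, a change of variables gives
\be
\Big|M_q(f,r)-\sum_i\pi_iM_q(f\circ\psi_i,r/|r_i|)\Big|\leq\|f\|_\infty\,e(r).\label{scaling}
\ee
If the pieces $\psi_iF$ were disjoint, $e(r)$ would vanish for small $r$. The next proposition takes the place of this fact.

\begin{prop}\label{error}
There is $c>0$ such that $e(r)=O(r^c)$ as $r\to0$.
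\end{prop}

\begin{proof}
For $q=1$ we have $e=0$. For other $q$ it is enough to prove that, for $i\neq j$ and some $c>0$,
\be
r^{\beta-1}\int\min\{g_i,g_j\}^q\,dx=O(r^c).\label{cross}
\ee
Indeed, if $q<1$ the integrand in $e(r)$ is at most $\sum_{i\neq j}\min\{g_i,g_j\}^q$. If $q>1$ it is at most a constant times $(\sum_ig_i)^{q-1}\sum_{i\neq j}\min\{g_i,g_j\}$, and we apply H\"older's inequality and Theorem \ref{shmerkin}.

Choose $k$ with $2^{-k}\asymp r$. Let $W(x)$ be the set of $w\in\cU_k$ for which $\psi_wF$ meets $B(x,r)$, and let $W_i(x)$ consist of those that begin with $i$. Since $p_w^q\asymp r^{-\beta}\pi_w$, there is a constant $C$ with
\be
g_i(x)\leq\sum_{w\in W_i(x)}p_w,\qquad\sum_{w\in W_i(x)}p_w^q\lesssim r^{-\beta}\psi_i\nu(B(x,Cr)).\label{words}
\ee
For $q<1$ it follows that $g_i^q\lesssim r^{-\beta}\psi_i\nu(B(x,Cr))$, and Proposition \ref{key} gives (\ref{cross}).

Now let $q>1$. Take $a>q$ and consider the self-similar measure $\tilde\mu$ with weights $p_i^{q/a}|r_i|^{\beta(q/a)}$. Its moment function satisfies $\tilde\beta(a)=\beta(q)-a\beta(q/a)$. We fix $a$ so close to $q$ that $\tilde\beta(a)>1-a$, so that $a$ is subcritical for $\tilde\mu$.

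Split $\cU_k$ into $O(k)$ classes, the $l$th consisting of the words with $2^{-l-1}<p_w\leq2^{-l}$. Let $n_l(x)$ be the number of words of class $l$ in $W(x)$. Then
$$\tilde\mu(B(x,Cr))\gtrsim n_l(x)\,2^{-lq/a}\,r^{\beta(q/a)},$$
so Theorem \ref{shmerkin} for $\tilde\mu$ gives, uniformly in $l$,
$$r^{\beta-1}2^{-lq}\int n_l^a\,dx\leq2^{o(k)}.$$
Given $\epsilon>0$, let $R(x)$ be the sum of $2^{-l}n_l(x)$ over those $l$ with $n_l(x)>2^{\epsilon k}$. For these $l$ we have $n_l^q\leq2^{-\epsilon(a-q)k}n_l^a$, and so
$$r^{\beta-1}\int R^q\,dx\leq2^{-\epsilon(a-q)k+o(k)}.$$
The other classes contribute $O(k2^{\epsilon k})$ words to $W(x)$. H\"older's inequality and (\ref{words}) now give
$$g_i(x)^q\lesssim R(x)^q+2^{q\epsilon k}r^{-\beta}\psi_i\nu(B(x,Cr)).$$
Taking $q\epsilon$ smaller than the exponent in (\ref{overlap}) proves (\ref{cross}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
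Put $\ell_i=-\log|r_i|$. Let $h(t)=M_q(e^{-t})$ for $t\geq0$ and $h(t)=0$ for $t<0$. Then
$$h(t)=\sum_i\pi_ih(t-\ell_i)+z(t),$$
where $z$ is piecewise continuous, vanishes for $t<0$, and is $O(e^{-ct})$ by (\ref{scaling}) and Proposition \ref{error}. The renewal theorem \cite{F,Fel} gives $h(t)=P(t)+o(1)$. Here $P$ is constant in the non-lattice case, and in the lattice case it is bounded and has each $\ell_i$ as a period. Its mean is
$$c_q=\int_0^\infty z\,dt\Big/\sum_i\pi_i\ell_i.$$

To see that $c_q>0$ we first prove a weak lower bound. Take $\cG$ from Lemma \ref{good}, and choose $k$ with $r\asymp2^{-k}$ and $r\geq(1+\operatorname{diam}F)2^{-k}$. If $w\in\cG$ and $|x-x_w|\leq2^{-k}$ then $\mu(B(x,r))\geq p_w$, and each $x$ has $O(2^{\epsilon k})$ such words $w$. Hence $M_q(r)\gtrsim2^{-\epsilon k}\pi(\cG)$. As $\epsilon$ is arbitrary, $h(t)\geq e^{-o(t)}$. If $c_q$ were zero we would have
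$$\sum_i\pi_i\int_{t-\ell_i}^th=\int_0^tz=-\int_t^\infty z=O(e^{-ct}),$$
a contradiction. So $c_q>0$. Since $r^{1-\beta}M_q(r)$ increases with $r$, we have $P(t')\gtrsim P(t)$ for $t-\ell_1\leq t'\leq t$, so $P$ is bounded away from zero. This proves (a) and (b).

For (c) we may assume that $f$ is bounded. For fixed $n$, iterating (\ref{scaling}) gives
$$M_q(f,r)=\sum_{|w|=n}\pi_wM_q(f\circ\psi_w,r/|r_w|)+o(1)\qquad(r\to0).$$
In both the lattice and non-lattice cases, $M_q(r/|r_w|)/M_q(r)\to1$. So every limit point of $M_q(f,r)/M_q(r)$ differs from $\sum_{|w|=n}\pi_wf(x_w)$ by at most the largest oscillation of $f$ on a set $\psi_wF$ with $|w|=n$. Letting $n\to\infty$ gives (c).
\end{proof}

One cannot take $E=E_0$ in Theorem \ref{main}. The following example uses lacunary near-overlaps in the spirit of \cite{Ba,Or}, spaced so that exponential separation is retained.

\begin{prop}\label{example}
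The family $\psi_1(x)=x/4$, $\psi_2(x)=(x+1)/4$, $\psi_3(x)=(x+\theta)/4$ is non-degenerate, with $s=\log3/\log4<1$. At $\theta=\sum_{j\geq0}4^{-4^j}$ it is exponentially separated, but for equal weights $M_2(r)\gtrsim(\log(1/r))^{1-s}$.
\end{prop}

\begin{proof}
We have $X_\theta(\bi)-X_\theta(\bj)=P+\theta Q$, where $P$ and $Q$ have base $4$ expansions with digits $0,\pm1$. These vanish only if all their digits do, which gives non-degeneracy. Likewise, distinct words of length $n$ satisfy $4^n(x_u-x_v)=P+\theta Q$ for integers $P,Q$, not both zero, with $|Q|\leq4^n$.

The partial sums of the given $\theta$ have denominators $Q_j=4^{4^j}$ and errors between $Q_j^{-4}$ and $2Q_j^{-4}$. If $Q\neq0$, compare $-P/Q$ with the first partial sum for which $Q_j^3\geq4|Q|$. This gives $|\theta+P/Q|\geq Q_j^{-4}\gtrsim|Q|^{-6}$, so the system is exponentially separated.

Fix $i\leq n$. At least $3^{n-2}n^{-s}$ words $u$ of length $n$ have the letter $3$ in position $i$ and the letter $1$ in every position $i+4^j\leq n$. Replace that $3$ by $1$ and those $1$s by $2$. The resulting word $v$ has $|x_u-x_v|\leq4^{-n}$, and different $i$ give different pairs $(u,v)$. For $r\asymp4^{-n}$ with $r\geq3\cdot4^{-n}$ it follows that
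$$M_2(r)\gtrsim r^{-s}\,9^{-n}\cdot n\,3^nn^{-s}\asymp n^{1-s}.\qedhere$$
\end{proof}

\section{Spectral triples for overlapping fractals and multifractals}

Throughout this section $\theta\notin E$. We begin with the gap triple of Connes. For overlapping sets the Hausdorff measure $\mathcal H^s(F)$ is often zero \cite{PSS}. The noncommutative integral is nevertheless non-degenerate, and it is given by the packing measure $\mathcal P^s$.

\begin{theo}\label{sets}
Suppose $s<1$. Then $0<\mathcal P^s(F)<\infty$, and the sets $\psi_iF\cap\psi_jF$ with $i\neq j$ have upper box dimension less than $s$. In the non-lattice case $F$ is Minkowski measurable with content $c_0$. In both cases, for the triple $(\ref{triple})$ formed from the gaps of $F$, the operator $\xi(f)|D|^{-s}$ is measurable for all $f\in C(F)$, with
$$\tau_\omega\big(\xi(f)|D|^{-s}\big)=\frac{2^s(1-s)c_0}{\mathcal P^s(F)}\int_Ff\,d\mathcal P^s.$$
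\end{theo}

\begin{proof}
Take $p_i=|r_i|^s$, so that $\beta(q)=s(1-q)$ and $\nu_q=\mu$ for all $q$. The length of the $r$-neighbourhood $F_r$ is $r^{1-s}M_0(r)$. So Theorem \ref{main} gives the Minkowski content, and Proposition \ref{error} with $q=0$ gives the bound on the box dimension.

The case $q=2$ gives $\int\mu(B(x,r))\,d\mu(x)\lesssim r^s$. By Fatou's lemma, the lower $s$-density of $\mu$ is finite almost everywhere. It is also bounded away from zero on $F$, since $B(x,r)$ contains a cylinder of ratio comparable to $r$. Hence $0<\mathcal P^s(F)<\infty$, see \cite[Proposition 2.2]{F}. As $\sum_i\mathcal P^s(\psi_iF)=\mathcal P^s(F)$, the overlaps are null. The normalised restriction of $\mathcal P^s$ to $F$ therefore satisfies the equation defining $\mu$, and so equals $\mu$.

Let $f$ be continuous and strictly positive, and put $f_n=f(b_n^-)+f(b_n^+)$ and $y_n=|I_n|/2$. Splitting $F_r$ among the gaps gives
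$$M_0(f,r)=r^{s-1}\sum_nf_n\min\{y_n,r\}+o(1).$$
Integrate against $dr/r$ over $[t,1]$. We have $\int_0^\infty\min\{y,r\}r^{s-2}\,dr=y^s/(s(1-s))$, and the truncation errors are $O(1)$ because $\sum_n\min\{y_n,t\}\lesssim t^{1-s}$. Theorem \ref{main} then yields
$$\sum_{y_n>t}f_ny_n^s\sim s(1-s)c_0\log(1/t)\int f\,d\mu.$$
Lemma \ref{trace} with $a_n=(2y_n)^s$ completes the proof.
\end{proof}

For a general overlapping measure the gaps cannot be used, since $F$ may be an interval. We use randomly placed intervals instead. Let $\Lambda$ be a compact interval containing the $1$-neighbourhood of $F$, and let $z_1,z_2,\dots$ be independent and uniformly distributed in $\Lambda$. Form the triple (\ref{triple}) from the intervals $I_n=B(z_n,1/n)$. Almost surely $S\supset\Lambda$.

As in \cite{FS}, the measure enters through a diagonal operator $G$, which here acts on the $n$th summand as $\mu(I_n)$. Thus $G^q|D|^{-\beta}$ acts on that summand as $\mu(I_n)^q|I_n|^\beta$.

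\begin{theo}\label{multi}
Let $p$ be any probability vector and let $q$ be subcritical. Almost surely, $\xi(f)G^q|D|^{-\beta(q)}$ is a measurable element of $\cL^{1,\infty}$ for all $f\in C(S)$, and
$$\tau_\omega\big(\xi(f)G^q|D|^{-\beta(q)}\big)=\frac{2^{\beta(q)+1}c_q}{|\Lambda|\,d_q}\int f\,d\nu_q.$$
The constant is positive and finite.
\end{theo}

\begin{proof}
Write $\beta=\beta(q)$ and $a_n=\mu(I_n)^q(2/n)^\beta$. Let $f$ range over a countable dense set of strictly positive continuous functions on the $1$-neighbourhood of $\Lambda$. Then
$$\mathbb E\big[f(z_n)a_n\big]=\frac{2^\beta}{|\Lambda|\,n}M_q(f,1/n).$$
Also $a_n\lesssim M_q(2/n)\lesssim1$, so the variance of $f(z_n)a_n$ is $O(1/n)$. Monotonicity of $r^{1-\beta}M_q(r)$ lets us compare the sum of the expectations with an integral against $dr/r$. Since $\sum1/(n\log^2n)<\infty$, Kolmogorov's strong law and Theorem \ref{main} give, almost surely,
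\be
\sum_{n\leq R}f(z_n)a_n\sim\frac{2^\beta c_q}{|\Lambda|}\log R\int f\,d\nu_q\qquad(R\to\infty).\label{lln}
\ee

It remains to reorder the terms by size. Suppose $q>0$, put $\alpha=-\beta'(q)$ and let $\epsilon>0$. For small $\eta>0$ the numbers $q\pm\eta$ are subcritical. By Theorem \ref{main}(a) for $q+\eta$, the expected sum of those $a_n$ for which $\mu(I_n)>n^{-\alpha+\epsilon}$ is
$$\lesssim\sum_nn^{\eta(\alpha-\epsilon)-\beta(q)+\beta(q+\eta)-1}=\sum_nn^{-1-\eta\epsilon+O(\eta^2)},$$
which is finite if $\eta$ is small enough. In the same way, $q-\eta$ deals with the terms for which $\mu(I_n)<n^{-\alpha-\epsilon}$. Recall that $d_q=\beta+q\alpha>0$. So almost surely, for every $\epsilon>0$, the terms $a_n$ outside $[n^{-d_q-\epsilon},n^{-d_q+\epsilon}]$ have finite sum. For $q=0$ this is immediate.

It follows that $a_n\to0$. Moreover, up to a bounded error, $\sum_{a_n>t}f(z_n)a_n$ lies between the sums in (\ref{lln}) with $R=t^{-1/(d_q\pm\epsilon)}$. Let $\epsilon\to0$, note that $f(b_n^\pm)=f(z_n)+o(1)$, and apply Lemma \ref{trace}.
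\end{proof}

\section{Further remarks}

The power saving in Proposition \ref{error} gives more than the leading term. By (\ref{scaling}), the function
$$\Big(1-\sum_ip_i^q|r_i|^{\beta(q)+z}\Big)\int_0^1r^{z-1}M_q(r)\,dr$$
extends holomorphically to a half-plane $\operatorname{Re}z>-c$. In a strip beyond the critical line, the poles of this multifractal zeta function therefore lie among the roots of the same equation as in the separated case.

We do not treat negative or critical values of $q$. The argument also gives no way of deciding whether a particular parameter lies in $E$. Proposition \ref{example} shows that this depends on finer arithmetic than exponential separation, and it is natural to ask whether Theorem \ref{main} holds for every system with algebraic coefficients and no exact overlaps.

\begin{thebibliography}{99}

\bibitem{Ba} S.~Baker, Iterated function systems with super-exponentially close cylinders, {\it Adv. Math.} {\bf 379} (2021).

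\bibitem{BF} J.~Barral and D.-J.~Feng, On multifractal formalism for self-similar measures with overlaps, {\it Math. Z.} {\bf 298} (2021).

\bibitem{C} A.~Connes, {\it Noncommutative Geometry}, Academic Press, 1994.

\bibitem{F} K.J.~Falconer, {\it Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{FS} K.J.~Falconer and A.~Samuel, Dixmier traces and coarse multifractal analysis, {\it Ergodic Theory Dynam. Systems} {\bf 31} (2011); arXiv:0905.3052.

\bibitem{Fel} W.~Feller, {\it An Introduction to Probability Theory and its Applications}, Vol.~II, 2nd ed., Wiley, 1971.

\bibitem{GI} D.~Guido and T.~Isola, Dimensions and singular traces for spectral triples, with applications to fractals, {\it J. Funct. Anal.} {\bf 203} (2003), 362--400.

\bibitem{H} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, {\it Ann. of Math.} {\bf 180} (2014), 773--822.

\bibitem{JR} T.~Jordan and A.~Rapaport, Dimension of ergodic measures projected onto self-similar sets with overlaps, {\it Proc. Lond. Math. Soc.} {\bf 122} (2021).

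\bibitem{KS} M.~Kesseb\"ohmer and T.~Samuel, Spectral metric spaces for Gibbs measures, {\it J. Funct. Anal.} {\bf 265} (2013).

\bibitem{KK} S.~Kittle and C.~Kogler, The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511.

\bibitem{La} S.P.~Lalley, The packing and covering functions of some self-similar fractals, {\it Indiana Univ. Math. J.} {\bf 37} (1988).

\bibitem{LW} K.-S.~Lau and J.~Wang, Mean quadratic variations and Fourier asymptotics of self-similar measures, {\it Monatsh. Math.} {\bf 115} (1993).

\bibitem{Ol} L.~Olsen, Multifractal tubes, in {\it Further Developments in Fractals and Related Fields}, Birkh\"auser, 2013.

\bibitem{OAI} OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint, 2026, github.com/openai/math.

\bibitem{Or} T.~Orponen, On the packing measure of self-similar sets, {\it Nonlinearity} {\bf 26} (2013).

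\bibitem{PSS} Y.~Peres, K.~Simon and B.~Solomyak, Self-similar sets of zero Hausdorff measure and positive packing measure, {\it Israel J. Math.} {\bf 117} (2000).

\bibitem{Sha} R.~Sharp, Spectral triples and Gibbs measures for expanding maps on Cantor sets, {\it J. Noncommut. Geom.} {\bf 6} (2012).

\bibitem{Shm} P.~Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, {\it Ann. of Math.} {\bf 189} (2019), 319--391.

\end{thebibliography}

\end{document}
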